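\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Unbounded random Taylor series]{Unbounded random Taylor series\\ cover the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Taylor series with independent symmetric coefficients and radius of convergence $1$ is either almost surely continuous on the closed disk, or almost surely takes every complex value infinitely often. This settles a question of J.-P.~Kahane with no regularity assumption, and includes the Rademacher case. For unbounded series with square-summable coefficients we prove more: the image of any boundary neighborhood, cut off at radius $r$, contains a disk of radius comparable to the maximum modulus at $r$.
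\end{abstract}

\maketitle

\section{Introduction}

We study the image of the unit disk $\D$ under a random Taylor series
\[
F(z)=\sum_{n\ge0}\xi_nz^n
\]
with independent complex coefficients and radius of convergence almost surely $1$. The main examples are $\xi_n=a_n\zeta_n$, where the $a_n$ are non-random and the $\zeta_n$ are Gaussian, Steinhaus or Rademacher variables. Such coefficients are \emph{symmetric}, meaning that $-\xi_n$ has the law of $\xi_n$.

When the coefficients are symmetric and $\sum|\xi_n|^2=\infty$ almost surely, the image is understood. Extending work of Offord \cite{Off}, Nazarov, Nishry and Sodin \cite[Theorem 1.3]{NNS} proved that almost surely
\begin{equation}\label{eq:NNS}
\sum_{z:\,F(z)=w}(1-|z|)=\infty\qquad\text{for every }w\in\C .
\end{equation}
At the other extreme, Billard's theorem \cite[Chap.~5]{Kah} says that an almost surely bounded series with symmetric coefficients almost surely extends continuously to $\overline\D$.

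Between these lie the unbounded series in the Hardy space $H^2$, for which the sums in \eqref{eq:NNS} are finite. Kahane asked whether a Gaussian Taylor series which is not continuous on $\overline\D$ must map onto $\C$ (see the quotation in \cite[Section 1]{NP}, and also \cite[Question 1.4]{NNS}). The best result we know of is due to Nishry and Paquette \cite{NP}. They proved that the image is dense when the $\zeta_n$ are identically distributed and rotationally invariant. They also proved that it equals $\C$ when the $\zeta_n$ are complex Gaussian and $a_n=n^{-1/2}\Omega(\log n)$ with $\Omega$ regularly varying. The Rademacher case is their Question~1.9.

Our first theorem answers these questions in full.

\begin{theorem}\label{thm:dichotomy}
Suppose that the $\xi_n$ are independent and symmetric, and that $F$ almost surely has radius of convergence $1$. Then either $F$ almost surely extends continuously to $\overline\D$, or $F$ almost surely takes every complex value infinitely often in $\D$.
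\end{theorem}

By the zero--one law and the two results quoted above, only unbounded series in $H^2$ need to be considered. For these we prove a local and quantitative statement, in which symmetry may also be replaced by a moment condition. Write $M_F(r)=\max_{|z|=r}|F(z)|$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Suppose that the $\xi_n$ are independent and satisfy one of the conditions
\begin{itemize}
\item[(S)] the $\xi_n$ are symmetric and $\sum|\xi_n|^2<\infty$ almost surely;
\item[(C)] $\E\xi_n=0$ for all $n$ and $\sum\E|\xi_n|^2<\infty$.
\end{itemize}
If $F$ is almost surely unbounded on $\D$, then almost surely, for every open set $U$ meeting the unit circle,
\[
F(U\cap r\D)\supset\D\bigl(0,cM_F(r)\bigr)\qquad\text{for all $r<1$ sufficiently close to }1 .
\]
In particular, $F(U\cap\D)=\C$.
\end{theorem}

The radius is optimal up to the value of $c$. The theorem also answers \cite[Question 1.10]{NP}.

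\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main}, almost surely the curve $\{F(re^{i\theta}):0\le r<1\}$ is dense in $\C$ for a residual set of $\theta$.
\end{corollary}

Indeed, the set of $\theta$ for which this curve meets a given open disk is open, and it is dense by the theorem, so Baire's theorem applies.

\subsection{Proof strategy}
The problem reduces to Rademacher series. As in \cite{NP}, from which we borrow the word \emph{homing}, we first bring $F$ close to all targets in a net and then pass from approximate to exact solutions. Both steps need new mechanisms.

\smallskip\noindent\textbf{Homing.}
For irregular coefficients there is no branching structure indexed by dyadic arcs. We instead attach a weight to each frequency, using the easy half of Pisier's duality theorem for random Fourier series \cite[Chap.~VI]{MP}. The weights satisfy an inequality of the kind found by Chang \cite{Cha}: a set of angles of moderate measure can correlate with only a small part of the frequencies. We reveal the signs of uncorrelated frequencies one by one and tilt a probability density on the circle after each, in the manner of a Riesz product or of stochastic localization \cite{Eld}. This lets a block of terms imitate any small prescribed function on a set of controlled measure.

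\smallskip\noindent\textbf{Coverage.}
Suppose that $F-w$ has no zeros, so that $\log|F-w|$ is harmonic. If one dyadic scale carries enough weight, we home to a point at which $F-w$ is tiny but the contribution of that scale is not. Harnack's inequality forbids this. Otherwise there are many scales, and we follow the minimum modulus of $F-w$ through them. At almost every scale the absence of zeros imposes a constraint on fresh signs, so it is exponentially unlikely.

\subsection{Discussion}
For non-random series with Hadamard gaps, the analogue of Theorem~\ref{thm:dichotomy} was conjectured by Paley and proved by Murai \cite{Mur}, following G.~and M.~Weiss \cite{WW} and Fuchs \cite{Fuc}. Descent towards a target through successive scales goes back to that literature.

The set $U$ in Theorem~\ref{thm:main} cannot be replaced by a Stolz sector. The unbounded series $F=\sum_k\pm z^{2^k}/k$ satisfies $(1-|z|)|F'(z)|\le C/\log\frac{e}{1-|z|}$, so each sector has an image of finite area. Ivrii \cite{Ivr} studies images of sectors for a random lacunary series outside $H^2$.

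Our method does not identify the best constant.

\begin{question}
For complex Gaussian coefficients, does Theorem~\ref{thm:main} hold for every $c<1$?
\end{question}

\subsection{Organization}
Section~\ref{sec:prelim} collects the tools and constructs the weights. Section~\ref{sec:homing} carries out the homing. Section~\ref{sec:small} contains the two arguments which turn approximate solutions into exact ones. Section~\ref{sec:large} combines them and proves Theorem~\ref{thm:main}.

\section{Coverage preliminaries}\label{sec:prelim}

\subsection*{Notation}
From now on we substitute $e^{iz}$ for the variable. Power series thus become $2\pi$-periodic functions of $z=x+iy$ in the upper half-plane $\HH$. We write $f_y(z)=f(z+iy)$. Integrals, norms and the measure $|\cdot|$ on $\T=\mathbb R/2\pi\mathbb Z$ are normalized to total mass $1$.

A \emph{Rademacher polynomial} is a finite sum
\[
T(z)=\sum_{n\in\Lambda}\eps_nt_ne^{inz},\qquad\Lambda\subset\{1,2,\dots\},
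\]
with non-random $t_n\neq0$ and independent uniform signs $\eps_n$. We put $\Phi(T)=\E\|T\|_\infty$, and let $T_B$ be the part of $T$ with frequencies in $B$. The norm $\|T\|_2$ is not random, and $\Phi(T_B)\le\Phi(T)$ by Jensen's inequality.

\subsection*{Concentration}
Let $s^2=\sum|b_n|^2$. If a real function $q$ of the signs changes by at most $2|b_n|$ when $\eps_n$ is flipped, then McDiarmid's inequality \cite{McD} gives
\begin{equation}\label{eq:McD}
\PP\bigl(\pm(q-\E q)\ge t\bigr)\le e^{-t^2/(2s^2)} .
\end{equation}
The Paley--Zygmund inequality gives $\PP(|\sum\eps_nb_n|\ge s/2)\ge3/16$. Hence, by symmetry,
\begin{equation}\label{eq:PZ}
\PP\Bigl(\sum\eps_nb_n\in D\Bigr)\le\tfrac{29}{32}\quad\text{for every open disk $D$ of radius at most }s/2 .
\end{equation}

\subsection*{Weights}

\begin{lemma}\label{lem:weights}
If $\Phi(T)\ge1$, there are $m_n\in[0,1]$, $n\in\Lambda$, with $\sum m_n|t_n|=1$ and the following property. Whenever $H\ge1$, $\|\phi\|_1\le1$ and $\|\phi\|_2^2\le e^H$,
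\[
\sum_nm_n^2\Bigl|\int\phi\,e^{inx}\Bigr|^2\le6H
\qquad\text{and}\qquad
\sum_nm_n^2\Bigl|\int\phi\,e^{2inx}\Bigr|^2\le6H .
\]
\end{lemma}

\begin{proof}
Regard $\Phi$ as a norm on coefficient vectors in $\C^\Lambda$. By the Hahn--Banach theorem there are $\lambda_n$ with $\sum\lambda_nt_n=\Phi(T)$ and $|\sum\lambda_nb_n|\le\Phi(b)$ for all $b$. In particular $|\lambda_n|\le1$.

Put $\phi_n=\int\phi e^{inx}$, $u_n=\overline{\lambda_n\phi_n}$ and $R(x)=\sum\eps_nu_ne^{inx}$. Let $p=2H$, with conjugate exponent $p'$. Interpolation gives $\|\phi\|_{p'}\le e^{H/p}=\sqrt e$, and Khinchin's inequality gives $\E\|R\|_p\le\sqrt p\,\|u\|_2$. Therefore
\[
\|u\|_2^2=\sum\lambda_nu_n\phi_n\le\E\sup_x\Bigl|\int\phi(t)R(x+t)\,dt\Bigr|\le\sqrt{2eH}\,\|u\|_2 .
\]
This proves the first inequality for the weights $|\lambda_n|$. The second follows by applying it to $\frac12(\phi(x/2)+\phi(x/2+\pi))$. Finally, set $m_n=|\lambda_n|/\sum_j|\lambda_jt_j|$, noting that the denominator is at least $1$.
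\end{proof}

\subsection*{Harmonic functions}

\begin{lemma}\label{lem:barrier}
Let $v$ be harmonic near the rectangle $\{|x-x_1|\le\ell,\ y'\le y\le\ell\}$, where $y'>0$. Suppose that $v\le K/y$ in the rectangle and $v\le\mu$ on its bottom side, with $K,\mu\ge0$. Then $v\le\mu+9Ky/\ell^2$ at the points of the rectangle with $|x-x_1|\le\ell/2$.
\end{lemma}

\begin{proof}
The harmonic function $\mu+Ky(|z-x_1-\ell|^{-2}+|z-x_1+\ell|^{-2}+\ell^{-2})$ dominates $v$ on the boundary of the rectangle.
\end{proof}

\begin{lemma}\label{lem:mass}
There are $R_0>100$ and a compact subset $\mathcal K$ of the half-disk $\HH\cap\D(0,R_0)$, lying in $\{\Im\omega\le1/10\}$, such that the following holds. If $u$ is positive and harmonic on this half-disk, $u(i)=1$ and $u(100i)\le20$, then $u(\omega)\ge80\Im\omega$ for some $\omega\in\mathcal K$.
\end{lemma}

\begin{proof}
Otherwise, Harnack's compactness theorem yields a positive harmonic $u$ on $\HH$ with $u(i)=1$, $u(100i)\le20$, and $u(\omega)\le80\Im\omega$ for $\Im\omega\le1/10$. The last bound forces the boundary measure in the Herglotz representation to vanish. Thus $u=\Im\omega$, contradicting $u(100i)\le20$.
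\end{proof}

\section{Homing}\label{sec:homing}

In this section $T$ is a Rademacher polynomial with
\begin{equation}\label{eq:T}
1\le\Phi(T)\le2,\qquad\|T\|_2\le\sigma,
\end{equation}
and $\sigma$ is sufficiently small. Fix weights $m_n$ as in Lemma~\ref{lem:weights}. Put
\[
\eta=10^{-4},\qquad\gamma=\eta e^{-2}/800,
\]
and let $c_*\le\gamma/480$ be a small positive absolute constant.

Split the frequencies according to the parity of $\lfloor\log_2n\rfloor$, and choose a class which carries at least half of $\sum m_n|t_n|$. For $j\in\mathbb Z$, the \emph{level} $\Lambda_j$ consists of the $n$ in that class with $2^{-j}m_n\le|t_n|<2^{1-j}m_n$. For $B\subset\Lambda_j$ define
\[
h(B)=\sum_{n\in B}m_n^2,\qquad g(B)=2^{-j}h(B),
\]
and abbreviate $h_j=h(\Lambda_j)$, $g_j=g(\Lambda_j)$. We will see that $B$ can move the value of $T$ by a multiple of $g(B)$, at a cost $e^{-O(h(B))}$ in the measure of the available angles. By definition,
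\begin{equation}\label{eq:levels}
\tfrac14\le\sum_jg_j\le1,\qquad4^{-j}h(B)\le\|T_B\|_2^2\le4^{1-j}h(B)\le4/h(B),
\end{equation}
the last inequality being for nonempty $B$.

\begin{lemma}\label{lem:select}
There is a finite set $\mathcal J$ of integers, all at least $\log_2(1/\sigma)$ and with largest element $k$, such that $\sum_{j\in\mathcal J}g_j\ge1/20$, the $h_j$ increase along $\mathcal J$, and for $j\in\mathcal J$,
\[
g_j\ge j^{-2},\qquad\sum_{i\in\mathcal J,\,i<j}h_i\le\tfrac52h_j,\qquad\sum_{i\in\mathcal J,\,i>j}g_i\ge\tfrac172^{-j/4}\ \text{ if }j<k .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:levels}, $g_j\le2^j\sigma^2$. So after discarding the levels with $j<\log_2(1/\sigma)$, and then those with $g_j<j^{-2}$, the sum of the $g_j$ is still at least $1/5$.

Among the remaining levels, keep those at which $2^{j/2}g_j$ is at least as large as at all earlier remaining levels. Any other remaining $j$ has $g_j<2^{-(j-i)/2}g_i$, where $i$ is the last kept level before $j$. The kept levels therefore have total at least $(1-2^{-1/2})/5>1/18$. For kept $i<j$ we have $h_i\le2^{-(j-i)/2}h_j$.

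Let $k$ be a kept level maximizing $2^{-k/4}+\sum_{j\le k,\ j\text{ kept}}g_j$, and let $\mathcal J$ consist of the kept levels up to $k$. Comparison with the last kept level gives $\sum_{\mathcal J}g_j\ge1/20$. Comparison with $j<k$ gives $\sum_{i\in\mathcal J,i>j}g_i\ge2^{-j/4}-2^{-k/4}\ge2^{-j/4}/7$.
\end{proof}

\begin{definition}
A \emph{route} is a list $D_1,\dots,D_r$ of disjoint sets of frequencies of the following form. It contains one set $B_j\subset\Lambda_j$ with $h(B_j)\ge h_j/4$ for each $j\in\mathcal J$, in increasing order of $j$. It may contain one more set $A\subset\Lambda_p$, with $p\in\mathcal J$ and $g(A)\ge p^{-140}$, placed immediately before the first $B_j$ for which $h_j\ge h(A)$.
\end{definition}

Thus $D_r=B_k$, and $A$ precedes $B_p$. Set
\[
\delta=k^32^{-k/2},\qquad\tau=k^{-150}.
\]
The main result of the section says that every small target can be approached within $\delta$, while a second quantity is kept at distance $\tau$ from zero.

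\begin{proposition}\label{prop:homing}
Fix $s_0>0$ and let $\sigma$ be sufficiently small in terms of $s_0$. Let $D_1,\dots,D_r$ be a route, let $y>0$ satisfy $ny\le2$ for all its frequencies, and put $X_l(x)=T_{D_l}(x+iy)$. Let $V_0,Z_0$ be non-random measurable functions on a non-random set $S\subset\T$, with $|S|\ge s_0$ and $|V_0|\le2c_*$. Let $\mathcal L\subset\{1,\dots,r-1\}$ and $\beta\in\{0,1\}$. With probability at least $1-C\sigma$, for every $|w|\le c_*$ there is $x\in S$ such that
\begin{equation}\label{eq:home}
\Bigl|V_0(x)+\sum_{l=1}^rX_l(x)-w\Bigr|\le\delta
\end{equation}
and, if $\mathcal L\ne\emptyset$,
\begin{equation}\label{eq:offset}
\Bigl|Z_0(x)+\sum_{l\in\mathcal L}X_l(x)-\beta w\Bigr|\ge\tau .
\end{equation}
\end{proposition}

\subsection{Steering one block}

\begin{lemma}\label{lem:steer}
Let $B$ be a set of frequencies with $m_n>0$ on $B$ and $h=\sum_Bm_n^2\ge5\eta^{-2}$. Let $X(x)=\sum_B\eps_nb_ne^{inx}$, where $|b_n|\ge\alpha m_n$ for some $\alpha>0$, and put $s=\|X\|_2$. Suppose that $|S|\ge e^{-200\eta^2h}$ and that $v:S\to\C$ is measurable with $|v|\le\eta\alpha h/400$. Then for $t\ge1$, with probability at least $1-e^{-t}$,
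\[
\bigl|\{x\in S:|X(x)-v(x)|\le9s\sqrt t\}\bigr|\ge e^{-5\eta^2h}|S| .
\]
\end{lemma}

\begin{proof}
We reveal the signs one at a time, in an order determined by the signs already seen. Let $V$ be the revealed part of $X$ minus $v$. We also maintain a probability density $\nu$ on $S$, initially $\mathbf 1_S/|S|$. Define $H$ by $e^H=8e^{4\eta^2h}/|S|$, so that $1\le H\le205\eta^2h$. We stop as soon as one of the following holds:
\begin{enumerate}
\item[(i)] $\int_{\{|V|\le s\}}\nu\ge1/2$;
\item[(ii)] $\|\nu\|_2^2>e^H$;
\item[(iii)] the sum of $m_n^2$ over the revealed $n$ is at least $h/2$.
\end{enumerate}

\smallskip\noindent\textbf{One step.}
Suppose we have not stopped. Put $\varphi(w)=\sqrt{|w|^2+s^2}$ and $u=V/\varphi(V)$. Then $|u|\le1$ and $\int|u|^2\nu\ge1/4$. By Lemma~\ref{lem:weights}, applied to $\bar u\nu$ and $\bar u^2\nu$, some unrevealed $n$ satisfies
\[
\Bigl|\int\bar ue^{inx}\nu\Bigr|^2+\Bigl|\int\bar u^2e^{2inx}\nu\Bigr|^2\le\frac{24H}h\le10^{-4}.
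\]
For this $n$, let $\phi=\Re(\bar ub_ne^{inx})/|b_n|$ and $\psi=\phi-\int\phi\nu$. Then $|\psi|\le2$. The identity $(\Re w)^2=\frac12|w|^2+\frac12\Re w^2$ gives
\[
\int\phi\psi\,\nu=\int\phi^2\nu-\Bigl(\int\phi\nu\Bigr)^2\ge\frac18-\frac1{200}-10^{-4}\ge\frac1{10}.
\]
Reveal $\eps_n$ and update
\[
V'=V+\eps_nb_ne^{inx},\qquad\nu'=(1-\eta m_n\eps_n\psi)\,\nu .
\]
The function $\nu'$ is again a probability density on $S$. Since the Hessian of $\varphi$ has norm at most $1/s$, averaging over $\eps_n$ yields
\begin{align}
\E_{\eps_n}\|\nu'\|_2^2&\le(1+4\eta^2m_n^2)\|\nu\|_2^2,\label{eq:entropy}\\
\E_{\eps_n}\int\varphi(V')\nu'&\le\int\varphi(V)\nu-\frac\eta{10}m_n|b_n|+\frac{|b_n|^2}{2s}.\label{eq:drift}
\end{align}

\smallskip\noindent\textbf{The stopping time.}
By \eqref{eq:entropy}, the final density has $\E\|\nu\|_2^2\le e^H/8$. So (ii) holds at the end with probability at most $1/8$.

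If $\sup|v|\le s$, we stop at once by (i). Otherwise, summing \eqref{eq:drift} up to the stopping time gives
\[
\frac\eta{10}\,\E\sum_{n\text{ revealed}}m_n|b_n|\le\sup|v|+\frac32s\le\frac52\sup|v| .
\]
Under (iii) the sum is at least $\alpha h/2$, so (iii) has probability at most $1/8$. Thus, with probability at least $3/4$, we end with (i) and $\|\nu\|_2^2\le e^H$.

Given the revealed signs, the unrevealed part $R$ of $X$ has $\E\int|R|^2\nu\le s^2$. With conditional probability at least $3/4$ we have $\int|R|^2\nu\le4s^2$, and hence $\int_{\{|R|>4s\}}\nu\le1/4$. Altogether, with probability more than $1/2$, the set $\{x\in S:|X-v|\le5s\}$ has $\nu$-mass at least $1/4$ and $\|\nu\|_2^2\le e^H$. By Cauchy--Schwarz its measure is then at least $e^{-H}/16\ge e^{-5\eta^2h}|S|$.

\smallskip\noindent\textbf{Amplification.}
Let $q$ be the least number for which the set $\{x\in S:|X-v|\le q\}$ has measure at least $e^{-5\eta^2h}|S|$. Flipping $\eps_n$ changes $q$ by at most $2|b_n|$. Since $\PP(q\le5s)>1/2$, the lower tail in \eqref{eq:McD} gives $\E q\le7s$. The upper tail now gives $\PP(q>9s\sqrt t)\le e^{-t}$.
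\end{proof}

\subsection{Following a route}

\begin{proof}[Proof of Proposition~\ref{prop:homing}]
Put
\[
c_l=\gamma g(D_l),\qquad d_l=\frac{\log h(D_l)}{\sqrt{h(D_l)}},\qquad H_l=\sum_{i\le l}h(D_i).
\]
Lemma~\ref{lem:select} and the placement of $A$ give
\begin{equation}\label{eq:route1}
H_{l-1}\le20h(D_l),\qquad h(D_l)\ge\sigma^{-1/2},\qquad\sum_lc_l\ge6c_*,\qquad d_r\le\delta .
\end{equation}
We also have
\begin{equation}\label{eq:route2}
10(d_l+\tau)\le\min\Bigl\{c_l,\sum_{i>l}c_i\Bigr\}\qquad(l<r).
\end{equation}
Indeed, if $D_l\subset\Lambda_j$, then $d_l\le2^{-j/3}$, $\tau\le j^{-150}$ and $c_l\ge\gamma j^{-140}$. The sum in \eqref{eq:route2} is at least $\frac\gamma4\max\{2^{-j/4}/7,k^{-2}\}$ if $D_l=B_j$, and at least $\frac\gamma4p^{-2}$ if $D_l=A$.

Let $\mathcal Q_l$ be the family of half-open dyadic squares of side $2^{-\lceil\log_2H_l\rceil}$ which meet $\D$. There are at most $CH_l^2$ of them. Each point of such a square $\mathsf q$ is within $d_l/2$ of its center $w_{\mathsf q}$. Write $V_l=V_0+X_1+\dots+X_l$, and let $\pi_l$ be the nearest-point projection onto $\{|w|\le c_l\}$.

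We construct sets $S_l(\mathsf q)$, $\mathsf q\in\mathcal Q_l$, by induction. Let $S'$ be the set attached to the square of $\mathcal Q_{l-1}$ containing $\mathsf q$, with $S'=S$ if $l=1$. On $S'$ define
\[
v(x)=\pi_l\bigl(w_{\mathsf q}-V_{l-1}(x)\bigr)+o(x).
\]
Here $o=0$ unless $\mathcal L\ne\emptyset$ and $l=\max\mathcal L$. In that case $o(x)$ is the first of the numbers $0$ and $2(\tau+d_l)$ for which
\begin{equation}\label{eq:choice}
\Bigl|Z_0(x)+\sum_{i\in\mathcal L,\,i<l}X_i(x)+v(x)-\beta w_{\mathsf q}\Bigr|\ge\tau+d_l .
\end{equation}
At least one of the two works. Set
\[
S_l(\mathsf q)=\{x\in S':|X_l(x)-v(x)|\le d_l/2\}.
\]

Suppose that all sets from the earlier steps satisfy $|S_i(\cdot)|\ge|S|e^{-5\eta^2H_i}$. Then $|S'|\ge e^{-200\eta^2h(D_l)}$ by \eqref{eq:route1}, and $|v|\le2c_l$ by \eqref{eq:route2}. Condition on the earlier blocks and apply Lemma~\ref{lem:steer} with $\alpha=e^{-2}2^{-j}$, where $D_l\subset\Lambda_j$, and $t=4\log h(D_l)$. By \eqref{eq:levels}, $9s\sqrt t\le d_l/2$. Hence $|S_l(\mathsf q)|\ge|S|e^{-5\eta^2H_l}$ for all $\mathsf q\in\mathcal Q_l$, except with probability $CH_l^{-2}$. Since $H_l\ge\frac{21}{20}H_{l-1}$, these probabilities sum to at most $C\sigma$.

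Outside the exceptional event, fix $|w|\le c_*$ and take $x\in S_r(\mathsf q)$, where $w\in\mathsf q$. Then \eqref{eq:offset} follows from \eqref{eq:choice}. The distances $e_l=|V_l(x)-w|$ satisfy
\[
e_l\le(e_{l-1}-c_l)_++3(d_l+\tau)\quad(l<r),\qquad e_r\le(e_{r-1}-c_r)_++d_r .
\]
As $e_0\le3c_*$, induction using \eqref{eq:route1} and \eqref{eq:route2} gives $e_l\le\frac12\sum_{i>l}c_i$ for $l<r$. Thus $e_{r-1}\le c_r$, and $e_r\le\delta$.
\end{proof}

\section{Covering small disks}\label{sec:small}

Fix an interval $I=[x_0-\ell_0,x_0+\ell_0]$ with $0<\ell_0\le1/2$, a number $y_*\in(0,\ell_0]$, and the box
\[
Q=\{|x-x_0|<6\ell_0,\ 0<y<6\ell_0\}.
\]
We write $2I$ and $4I$ for concentric dilates of $I$. Constants, and the meaning of ``large'', may depend on $I$ and $y_*$.

\subsection{One scale}
Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $(1/2,3)$ and equal to $1$ on $[1,2]$. Let $\chi_y$ be the operator which multiplies the $n$th coefficient of a series by $\chi(ny)$.

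\begin{lemma}\label{lem:one}
Fix $C_1\ge1$ and let $k$ be large. Let $f$ be a bounded power series with no zeros in $Q$. Suppose that $x\in I$, $0<y\le2^{-k/2}$, $|f(x+iy)|\le k^32^{-k/2}$, and
\[
|f(x'+iy')|\le C_1(1+|x'-x|/y')\quad\text{throughout }\HH .
\]
Then $|(\chi_yf)(x+iy)|\le k^{-200}$.
\end{lemma}

\begin{proof}
Put $R=k^{1/8}$. The rectangle $\{|x'-x|<3Ry,\ y/2<y'<3Ry\}$ lies in $Q$, and $u=\log(7C_1R/|f|)$ is nonnegative and harmonic on it. Also $u(x+iy)\ge k/4$.

Let $|s|\le R$. Apply Harnack's inequality from $x+iy$ up to height $(R+\frac12)y$, then horizontally, then down to $x+sy+iy$. The vertical moves cost a factor $4R$ each, and the horizontal move costs a constant. So $u(x+sy+iy)\ge ck/R^2$, that is,
\[
|f(x+sy+iy)|\le7C_1Re^{-ck^{3/4}}\qquad(|s|\le R).
\]
Now $(\chi_yf)(x+iy)=\int_{\mathbb R}\check\chi(s)f(x+sy+iy)\,ds$ for a Schwartz function $\check\chi$. The range $|s|\le R$ is controlled by the last bound. By the growth assumption, the remaining range contributes $O(R^{-m})$ for every $m$.
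\end{proof}

\subsection{Many scales}
Let $L$ be large. Call $f$ \emph{admissible} if it is analytic, zero-free and bounded by $1$ on $Q$, and
\begin{equation}\label{eq:adm}
\max_{x\in I}|f(x+iy)|\ge e^{-\sqrt L}\qquad(0<y\le y_*).
\end{equation}
The function $v=-\log|f|$ is then nonnegative and harmonic on $Q$. By \eqref{eq:adm} and Harnack's inequality, $v(x+i\ell_0)\le C\sqrt L$ for $x\in4I$. Harnack's inequality in the disks $\D(x+i\ell_0,\ell_0)$ then gives
\begin{equation}\label{eq:K}
v(x+iy)\le K/y\qquad(x\in4I,\ 0<y\le\ell_0),\qquad K=C\sqrt L .
\end{equation}

\begin{proposition}\label{prop:many}
Let $J$ be large and $L=J^{1/20}$. Let $X_1,\dots,X_J$ be independent Rademacher polynomials, with the frequencies of $X_i$ in $[M_i,2M_i)$. Assume that
\[
M_1\ge e^{4L},\qquad M_{i+1}\ge L^2M_i,\qquad\|X_i\|_2\ge\rho\ge e^{-\sqrt L}.
\]
Let $G$ be a non-random analytic function on $\HH$, and put $d=J^{0.8}\rho$. Let $\mathcal B$ be the event that $\|X_i+\dots+X_J\|_\infty\le1$ for all $i$, and that for some $|w|\le1$ the function $f=G+\sum_iX_i-w$ is admissible and satisfies
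\[
\min_{x\in I}|f(x+iL/M_1)|\le d .
\]
Then $\PP(\mathcal B)\le e^{-J/300}$.
\end{proposition}

The omitted value $w$ depends on the signs, and the minimum modulus of $f$ may be smaller than the precision to which we know $w$. The next lemma handles this situation.

\begin{lemma}\label{lem:rigid}
Let $M\ge e^{4L}$. Let $\mathcal F$ be a finite family of admissible functions, and let $f^*\in\mathcal F$. Suppose that each $f\in\mathcal F$ has the form $f=f^*+c_f+e_f$, where $c_f$ is a constant and
\[
|c_f|\le2e^{-L},\qquad|e_f(x+iy)|\le2e^{-My}.
\]
If $|f^*(x+iL/M)|\le e^{-L/4}$ for some $x\in2I$, then there is a point $\zeta\in Q$, with $\theta=M\Im\zeta\ge cL$, such that $|e_f(\zeta)|\le5e^{-10\theta}$ for all $f\in\mathcal F$.
\end{lemma}

\begin{proof}
Let $v=-\log|f^*|$, and define $\lambda\in[L,\infty]$ by $\max_f|c_f|=2e^{-\lambda}$.

\smallskip\noindent\textbf{Choice of a height.}
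Put $\ell=M^{-1/4}$ and $Y_t=2^tL$. Let $I^t$ be $2I$ extended by $t\ell$ at both ends. Call an integer $t\ge0$ \emph{high} if $v(x+iY_t/M)\ge Y_t/8$ for some $x\in I^t$. By hypothesis $0$ is high. By \eqref{eq:K}, the index with $\frac12M^{2/3}<Y_t\le M^{2/3}$ is not high.

Let $t$ be the first index for which $t+1$ is not high or $Y_{t+1}>\lambda$, and write $Y=Y_t$. Then $t$ is high, $t\le\log_2M$, and $L\le Y\le\min\{\lambda,M^{2/3}\}$. By \eqref{eq:adm} and the intermediate value theorem, there is $x_1\in I^t$ with $v(x_1+iY/M)=Y/8$.

Use the coordinate $\omega$ given by $z=x_1+\omega Y/M$. The half-disk of Lemma~\ref{lem:mass} corresponds to a subset of $Q$. On it, $u=8v/Y$ is positive and harmonic, with $u(i)=1$.

\smallskip\noindent\textbf{Comparison within the family.}
On $|\omega-i|\le1/4$, Harnack's inequality gives $v\le5Y/24$, while $|f-f^*|\le4e^{-3Y/4}$. A branch $\Gamma$ of $\log(f/f^*)$ therefore satisfies $|\Gamma|\le e^{-Y/3}$ there.

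Harnack's inequality for $-\log|f|$ and $-\log|f^*|$ gives $\Re\Gamma=O(Y)$ on every fixed compact subset of the half-disk. Hence $\Gamma=O(Y)$ on every such subset. By the two-constants theorem, $|\Gamma|\le CYe^{-cY}$ on $\mathcal K\cup\{100i\}$. In particular,
\begin{equation}\label{eq:agree}
|f|\le2|f^*|\quad\text{on }\mathcal K\cup\{100i\},\qquad f\in\mathcal F .
\end{equation}

\smallskip\noindent\textbf{The point $\zeta$.}
We claim that $u(100i)\le20$. If $t+1$ is not high, then $v\le Y/4$ at height $2Y/M$ over $[x_1-\ell,x_1+\ell]$. Lemma~\ref{lem:barrier} gives
\[
v(x_1+100iY/M)\le Y/4+900KY/\sqrt M\le Y/2 .
\]
If instead $\lambda<2Y$, choose $f$ with $|c_f|=2e^{-\lambda}$. At $\omega=100i$, \eqref{eq:agree} gives
\[
2e^{-2Y}\le|c_f|\le3|f^*|+2e^{-100Y},
\]
so $v\le2Y+\log3$ there. The claim follows in both cases.

Lemma~\ref{lem:mass} now provides $\omega\in\mathcal K$ with $u(\omega)\ge80\Im\omega$. Let $\zeta$ be the corresponding point. Then $\theta=Y\Im\omega\in[cY,Y/10]$ and $|f^*(\zeta)|\le e^{-10\theta}$. Since $|c_f|\le2e^{-Y}\le2e^{-10\theta}$, the conclusion follows from \eqref{eq:agree}.
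\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:many}]
Cover $\overline\D$ by $Ce^{2L}$ disks of radius $e^{-L}$. Fix one of them, with center $w_0$, and let $\mathcal B_0$ be the part of $\mathcal B$ on which $w$ can be chosen in this disk. It suffices to prove $\PP(\mathcal B_0)\le e^{-J/200}$. For each outcome in $\mathcal B_0$ fix such a $w$, and identify the outcome with its function $f$. By the Schwarz lemma, on $\mathcal B_0$,
\begin{equation}\label{eq:tail}
|(X_i+\dots+X_J)(x+iy)|\le e^{-M_iy}.
\end{equation}

\smallskip\noindent\textbf{Minimum modulus.}
Put $y_i=L/M_i$ and $\ell_i=M_i^{-1/4}$. Let $I_1=I$, and let $I_{i+1}$ be $I_i$ extended by $\ell_i$ at both ends. All these intervals lie in $2I$. For $f\in\mathcal B_0$ and $v=-\log|f|$, set
\[
\mu_i(f)=\max_{x\in I_i}v(x+iy_i),\qquad\Delta_i=\mu_{i+1}(f)-\mu_i(f).
\]
By Lemma~\ref{lem:barrier} and \eqref{eq:K},
\begin{equation}\label{eq:maxp}
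v\le\mu_{i+1}(f)+e^{-L}\quad\text{on }\overline{\D}(x+iy_i,\,y_i-y_{i+1}),\qquad x\in I_i .
\end{equation}
Consequently $\Delta_i\ge-e^{-L}$ and $\mu_i(f)\ge\log(1/d)-Je^{-L}$.

For $i<J$ and each value of $(X_1,\dots,X_{i-1})$, we will define a point $\zeta_i$ and an open disk $D_i$, of radius at most half the standard deviation of $X_i(\zeta_i)$. Let $\mathcal F$ be the family of $f\in\mathcal B_0$ with this value of $(X_1,\dots,X_{i-1})$. If $\mathcal F$ is empty, take $D_i$ empty. Otherwise fix $f^*\in\mathcal F$, and mark its data with a star. For $f\in\mathcal F$ we have $f=f^*+c_f+e_f$, where
\[
c_f=w^*-w,\qquad e_f=\sum_{l\ge i}(X_l-X_l^*).
\]
These satisfy the bounds of Lemma~\ref{lem:rigid} with $M=M_i$.

\smallskip\noindent\textbf{Steps with $\mu_i(f^*)>L/4$.}
Take $\zeta_i=\zeta$ from Lemma~\ref{lem:rigid}. By that lemma and \eqref{eq:tail}, every $f\in\mathcal F$ satisfies
\[
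\Bigl|X_i(\zeta_i)-\sum_{l\ge i}X_l^*(\zeta_i)\Bigr|<6e^{-10\theta}.
\]
This inequality defines $D_i$. Its radius is small enough, because the standard deviation of $X_i(\zeta_i)$ is at least $e^{-2\theta}\rho$ and $\theta\ge cL$.

\smallskip\noindent\textbf{Steps with $\mu_i(f^*)\le L/4$.}
Call such a step \emph{moderate}. Let $z^*=x^*+iy_i$ attain $\mu_i(f^*)$, and put $\zeta_i=x^*+i/M_i$. At height $y_i$ over $I_i$, every $f\in\mathcal F$ has $|f-f^*|\le4e^{-L}$, and hence $|v-v^*|\le e^{-L/2}$. It follows that
\[
\mu_i(f)\le L/4+1,\qquad v(z^*)\ge\mu_i(f)-2e^{-L/2},\qquad|f(z^*)|\le2d .
\]
Apply the Borel--Carath\'eodory inequality to $\log f$ on the disk in \eqref{eq:maxp} centered at $z^*$. The point $\zeta_i$ is at distance at least $1/(2M_i)$ from its boundary, so
\[
|\log f(\zeta_i)-\log f(z^*)|\le4L(\Delta_i+3e^{-L/2}).
\]
Set $\Delta_*=\rho/(1000Ld)=10^{-3}J^{-0.85}$. If $\Delta_i\le\Delta_*$, the right side is at most $5L\Delta_*$, and thus $|f(\zeta_i)-f(z^*)|\le\rho/50$. Together with \eqref{eq:tail}, this places $X_i(\zeta_i)$ in the disk
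\[
D_i=\D\Bigl(f^*(z^*)+w_0-G(\zeta_i)-\sum_{l<i}X_l(\zeta_i),\ \rho/40\Bigr).
\]
The standard deviation of $X_i(\zeta_i)$ is at least $e^{-2}\rho$, so this radius is also small enough.

\smallskip\noindent\textbf{Counting.}
Fix $f\in\mathcal B_0$. We have shown that $X_i(\zeta_i)\in D_i$ unless step $i$ is moderate and $\Delta_i>\Delta_*$. The sum of all $\Delta_i$ before the last moderate step is at most $L/4+1$, and each is at least $-e^{-L}$. So the number of exceptions is at most
\[
1+(L/4+2)/\Delta_*\le10^3J^{0.9}.
\]
Hence on $\mathcal B_0$ we have $X_i(\zeta_i)\in D_i$ for at least $0.98J$ indices. By \eqref{eq:PZ}, each of these events has conditional probability at most $29/32$ given $X_1,\dots,X_{i-1}$. The Azuma--Hoeffding inequality gives $\PP(\mathcal B_0)\le e^{-J/200}$.
\end{proof}

\section{Covering large disks}\label{sec:large}

We keep the interval $I$ and the box $Q$ of Section~\ref{sec:small}.

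\begin{proposition}\label{prop:cover}
Let $c_*$ be a sufficiently small absolute constant. Fix a polynomial $P$ in $e^{iz}$ with $\|P\|_\infty\le c_*$, a set $E\subset I$ of positive measure, and $\kappa\in(0,c_*]$. For all sufficiently small $\sigma$ the following holds. Let $T$ satisfy \eqref{eq:T}, and let $G$ be a non-random power series with
\[
\|G-P\|_2\le c_*\kappa|E|^{1/2},\qquad\|G\|_\infty\le\sigma^{-4}.
\]
Then, with probability at least $1-C\sigma$,
\[
(G+T)(Q)\supset\mathcal W:=\{w:|w|\le c_*,\ \operatorname{dist}(w,P(E))\ge\kappa\}.
\]
\end{proposition}

\begin{proof}
Choose $y_*\le\ell_0$ so that $\|P_y-P\|_\infty\le\kappa/4$ for $y\le y_*$. By \eqref{eq:McD}, we may discard the event $\|T\|_\infty>3$.

\smallskip\noindent\textbf{Choice of scales.}
Use the levels of Section~\ref{sec:homing}. For $j\in\mathcal J$, let $N_j$ be the least power of $2$ with $h(\Lambda_j\cap[1,2N_j))\ge h_j/2$. Let $N=N_p$ be the largest $N_j$. Since $m_n\le1$, we have $N\ge h_k/4\ge2^k/(4k^2)$.

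The \emph{cells} $\Lambda_p\cap[M,2M)$, with $M\ge N$ a power of $2$, carry more than half of $h_p$. Order them by decreasing $h$ and use $\sum_qq^{-4/3}<4$. We find an integer $q\ge1$ and $q$ distinct cells $A$ with
\begin{equation}\label{eq:cells}
h(A)\ge\tfrac18h_p\,q^{-4/3}.
\end{equation}

\smallskip\noindent\textbf{The initial set.}
Below we choose a route and a height $y\le1/N$. For small $\sigma$, such a height satisfies $y\le y_*$ and $\chi_yP=0$. Condition on the signs outside the route, and put
\[
\widetilde G=G+T-\sum_lT_{D_l},\qquad V_0(x)=\widetilde G(x+iy),\qquad W_0(x)=(\chi_y\widetilde G)(x+iy).
\]
We have $\|\widetilde G-P\|_2\le2c_*\kappa|E|^{1/2}$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. By Chebyshev's inequality and the maximal theorem, if $c_*$ is small there is $S\subset E$, with $|S|\ge|E|/2$, on which
\begin{equation}\label{eq:S}
|V_0-P|\le\kappa/2,\qquad|V_0-W_0-P|\le\kappa/2,\qquad\mathcal M(G-P)\le1 .
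\end{equation}
In particular $|V_0|\le2c_*$ on $S$. Chebyshev's inequality also shows that, for every choice of signs,
\begin{equation}\label{eq:notsmall}
\max_{x\in I}|(G+T)(x+iy')-w|\ge\kappa/2\qquad(w\in\mathcal W,\ 0<y'\le y_*).
\end{equation}

\smallskip\noindent\textbf{The case $q<p^{100}$.}
Take a cell $A=\Lambda_p\cap[M,2M)$ satisfying \eqref{eq:cells}, so that $g(A)\ge p^{-140}$. Put $y=1/M$. Call a set of frequencies \emph{upper} if it lies in $[M,2M)$, and \emph{lower} if it lies in $[1,M/2)$. The multiplier $\chi(ny)$ equals $1$ on upper sets and $0$ on lower sets.

By our choice of a parity class, no level meets $[M/2,M)$. So each $\Lambda_j$, $j\in\mathcal J$, contains an upper or lower set $B_j$ with $h(B_j)\ge h_j/4$. These sets form our route, to which we add $A$ if no $B_j$ is upper. Apply Proposition~\ref{prop:homing} as follows.
\begin{itemize}
\item If $B_k$ is lower, let $\mathcal L$ index the upper sets, and take $Z_0=W_0$, $\beta=0$. Here $\mathcal L\ne\emptyset$.
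\item If $B_k$ is upper, let $\mathcal L$ index the lower sets, and take $Z_0=V_0-W_0$, $\beta=1$. If $\mathcal L=\emptyset$, then \eqref{eq:offset} holds anyway for $w\in\mathcal W$, by \eqref{eq:S}.
\end{itemize}
Let $w\in\mathcal W$ and $f=G+T-w$. The expression in \eqref{eq:offset} is $(\chi_yf)(x+iy)$ in the first case, and $(f-\chi_yf)(x+iy)$ in the second. So outside an event of probability $C\sigma$, for every $w\in\mathcal W$ there is $x\in S$ with
\[
|f(x+iy)|\le\delta,\qquad|(\chi_yf)(x+iy)|\ge\tau-\delta>k^{-200}.
\]
The Poisson formula gives
\[
|(G-P)(x'+iy')|\le C(1+|x'-x|/y')\,\mathcal M(G-P)(x).
\]
Thus $f$ satisfies the growth condition of Lemma~\ref{lem:one} with an absolute constant $C_1$. That lemma shows that $f$ has a zero in $Q$.

\smallskip\noindent\textbf{The case $q\ge p^{100}$.}
Put $J=\lfloor q^{0.95}\rfloor$ and $L=J^{1/20}$. List the $q$ cells by increasing frequency, discard the first $\lfloor q/2\rfloor$, and take every $\lceil\log_2q\rceil$th of the rest. This supplies $J$ cells $A_i\subset[M_i,2M_i)$ with
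\[
M_1\ge2^{\lfloor q/2\rfloor}N\ge\max\{e^{4L},LN\},\qquad M_{i+1}\ge qM_i\ge L^2M_i .
\]
Apply Proposition~\ref{prop:homing} to the route $B_j=\Lambda_j\cap[1,2N)$, with $y=L/M_1$ and $\mathcal L=\emptyset$. Outside an event of probability $C\sigma$, for all $w\in\mathcal W$,
\[
\min_{x\in I}|(G+T)(x+iL/M_1)-w|\le\delta\le p^32^{-p/2}.
\]

Now put $X_i=\sigma^5T_{A_i}$ and $\rho=\frac13\sigma^52^{-p/2}p^{-1}q^{-2/3}$. By \eqref{eq:levels} and \eqref{eq:cells}, $\|X_i\|_2\ge\rho$. Since $\sigma\ge2^{-p}$ and $q\ge p^{100}$,
\[
\min\{\rho,\sigma^5\kappa/2\}\ge e^{-\sqrt L},\qquad\sigma^5\delta\le3p^4q^{2/3}\rho\le J^{0.8}\rho .
\]
By L\'evy's maximal inequality, $\max_i\|X_i+\dots+X_J\|_\infty\le1$ except with probability $4\sigma^5$.

Suppose that none of the exceptional events occurs, and that $G+T$ omits some $w\in\mathcal W$ on $Q$. Then $\sigma^5(G+T-w)$ is admissible by \eqref{eq:notsmall}. So the event $\mathcal B$ of Proposition~\ref{prop:many} occurs, with $\sigma^5(G+T)-\sum X_i$ in the role of $G$. Conditioning on the signs outside $\bigcup A_i$, we see that this has probability at most $e^{-J/300}\le\sigma$.
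\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $M_F(r)\to\infty$, we may assume $\xi_0=0$, at the cost of decreasing $c$.

\smallskip\noindent\textbf{Reduction to random signs.}
It suffices to treat
\[
F=F^0+\sum_{n\ge1}\eps_na_ne^{inz},
\]
where $F^0\in H^2$ and $a\in\ell^2$ are non-random, and $\Phi(y):=\E\|(F-F^0)_y\|_\infty$ satisfies
\begin{equation}\label{eq:reduce}
\lim_{y\to0}\Phi(y)=\infty,\qquad\|F^0_y\|_\infty\le16\Phi(y)\quad\text{for small }y .
\end{equation}
Under (S), multiply the coefficients by independent signs and condition on the original coefficients. This gives the stated form with $F^0=0$.

Under (C), let $F'=\sum\xi_n'e^{inz}$ be an independent copy of $F$. Put $F^0=(F+F')/2$ and $a_n=(\xi_n-\xi'_n)/2$. The series $F^0+\sum\eps_na_ne^{inz}$ has the law of $F$. The function $\mu(y)=\E\|F_y\|_\infty$ is continuous and monotone, and tends to infinity as $y\to0$. We have $\E\|F^0_y\|_\infty\le\mu(y)$. Jensen's inequality gives
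\[
\E\Phi(y)=\tfrac12\E\|F_y-F_y'\|_\infty\ge\tfrac12\mu(y).
\]
By the Efron--Stein inequality, $\|F^0_y\|_\infty$ and $\Phi(y)$ have variance at most $C\sum\E|\xi_n|^2$. At the heights where $\mu(y)=2^m$, Borel--Cantelli therefore gives $\|F_y^0\|_\infty\le2^{m+1}$ and $\Phi(y)\ge2^{m-2}$ for all large $m$. Monotonicity yields \eqref{eq:reduce} almost surely, and we condition on $(\xi,\xi')$.

It also suffices to replace $U$ by the box
\[
Q^+=\{|x-x_0|<6\ell_0,\ 0<y<7\ell_0\}
\]
for one fixed interval $I$, since countably many such boxes serve for all $U$.

\smallskip\noindent\textbf{Every value is taken.}
Fix $R,\epsilon>0$. Almost surely $F$ is a nonconstant $H^2$ function, so its boundary function is not almost everywhere constant on $I$. Hence there is $\kappa\in(0,c_*]$ for which the following has probability at least $1-\epsilon$: there are two subsets of $I$, each of measure at least $2\kappa$, whose images under $F$ are at distance at least $4\kappa$.

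Choose $n_0$ so that the $\ell^2$ norms of the coefficients of $F^0$ and of $a$ beyond $n_0$ sum to at most $c_*\kappa^2/2$. Let $P$ be the partial sum of $F$ of degree $n_0$. It takes finitely many values, and $|\{|F-P|>\kappa\}|\le\kappa$. With probability at least $1-\epsilon$, there are thus sets $E_1,E_2\subset I$, depending only on $P$, with
\[
|E_1|,|E_2|\ge\kappa,\qquad\operatorname{dist}(P(E_1),P(E_2))\ge2\kappa .
\]
Divide $F$, $R$ and $\kappa$ by a common constant, at least $1$, so that $R\le c_*$ and every value of $P$ has $\|P\|_\infty\le c_*$. The two tail norms then sum to at most $\frac12c_*\kappa|E_i|^{1/2}$.

Let $y$ be small. Cut the terms of $(F-F^0)_y$ of degree greater than $n_0$ into consecutive blocks, ending each as soon as its expected supremum reaches $1$. Each completed block $T$ has $1\le\Phi(T)\le2$, and the leftover terms have expected supremum at most $1$. By subadditivity there are at least $\Phi(y)/4$ completed blocks. One of them therefore has $\|T\|_2\le\sigma:=2\Phi(y)^{-1/2}$.

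The function $G=F_y-T$ is independent of $T$. For small $y$ it satisfies $\|G-P\|_2\le c_*\kappa|E_i|^{1/2}$. Also $\E\|G\|_\infty\le68\sigma^{-2}$, so $\|G\|_\infty\le\sigma^{-4}$ except with probability $68\sigma^2$. Condition on $G$ and $P$, and apply Proposition~\ref{prop:cover} to $E_1$ and to $E_2$. Every $w$ is at distance at least $\kappa$ from one of the sets $P(E_i)$. Therefore
\[
\PP\bigl(F(Q^+)\supset\overline\D(0,R)\bigr)\ge1-\epsilon-C\sigma .
\]
Letting $y\to0$, then $\epsilon\to0$ and $R\to\infty$, we conclude that $F(Q^+)=\C$ almost surely.

\smallskip\noindent\textbf{The size of the covered disk.}
For large $m$, choose $y_m$ with $\Phi(y_m)=2^m$. Let $T$ be a partial sum of $2^{1-m}(F-F^0)_{y_m}$, so long that the remaining coefficients have absolute sum at most $1$. Put $G=2^{1-m}F_{y_m}-T$. Then \eqref{eq:T} holds with $\sigma=2^{1-m}\|a\|_2$, while $\|G\|_\infty\le33$ and $\|G\|_2=O(2^{-m})$.

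Apply Proposition~\ref{prop:cover} with $P=0$, $E=I$ and $\kappa=c_*/2$. By Borel--Cantelli, almost surely
\[
F(Q+iy_m)\supset\{c_*2^{m-2}\le|w|\le c_*2^{m-1}\}\qquad\text{for all large }m .
\]
Consecutive annuli share a boundary circle, so together they cover the complement of a disk. The open sets $F(Q^+\cap\{\Im z>y\})$ increase to $\C$ as $y\to0$. By compactness, one of them contains that disk. Hence, for all large $m$ and $y_{m+1}<y\le y_m$,
\[
F(Q^+\cap\{\Im z>y\})\supset\D(0,c_*2^{m-1}).
\]
Finally, \eqref{eq:McD}, \eqref{eq:reduce} and Borel--Cantelli give $\|F_y\|_\infty\le\|F_{y_{m+1}}\|_\infty\le36\cdot2^m$ for all large $m$. This proves the theorem with $c=c_*/100$.
\end{proof}

\end{document}
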